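# Stable three-dimensional electron holes in a strongly magnetized plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct linearly stable Bernstein–Greene–Kruskal (BGK) modes that are localized in all three space directions, for the Vlasov–Poisson system in the limit of an infinitely strong magnetic field. The background is any even, Penrose stable profile with a nondegenerate local minimum at zero velocity and a mild lower bound on its tail. Such profiles exist arbitrarily close to the Maxwellian. No symmetry is imposed on the perturbations. The linearized operator has purely imaginary spectrum, and well-prepared perturbations are Landau damped up to a displacement of the hole. The proof reduces the dielectric operator to that of a self-attracting core. It then shows that every neutral oscillation of the core is absorbed by slow free electrons, through a uniqueness theorem for an integral transform along their trajectories.

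## 1. Introduction

This paper concerns the Vlasov–Poisson system in an infinitely strong, uniform magnetic field,

$$\partial_t\mathfrak f+v\,\partial_x\mathfrak f+\partial_x\phi\,\partial_v\mathfrak f=0,\qquad \Delta\phi=\int_{\mathbb R}\mathfrak f\,dv-1. \tag{1.1}$$

The position is $X=(x,y)\in\mathbb R\times\mathbb R^2$, with $x$ along the field, and $v\in\mathbb R$ is the parallel velocity. The ions form a fixed background of unit density. Each electron stays on its field line $\{y=\text{const}\}$, and the lines interact through the three-dimensional Laplacian. System (1.1) is the leading-order guiding-center approximation [GSR, FR], and it is the usual setting for three-dimensional solitary structures in space plasmas [CP, CTT, H2].

A function $\mathfrak f=F(E)$ of the energy $E=v^2/2-\phi(X)$ is a steady state as soon as it satisfies the Poisson equation. When $\phi$ is positive and decays at infinity, it is called an *electron hole*. Small perturbations $(f,\psi)$ satisfy

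$$\partial_tf+Df+F'(E)\,v\,\partial_x\psi=0,\qquad \Delta\psi=\int f\,dv,\qquad D:=v\partial_x+\partial_x\phi\,\partial_v. \tag{1.2}$$

Satellites routinely observe long-lived holes that are localized both along and across the field [H3]. We prove that stable ones exist for (1.1). Informally:

1. A small hole consists of a *core* of missing electrons, which attract each other through a screened Coulomb force.
2. The core cannot grow on its own, but it might oscillate. The free electrons then decide between growth and decay.
3. If the background has a local minimum at $v=0$, the free electrons damp every such oscillation.

### 1.1. Homogeneous equilibria

Let $\mu(v)=F_0(v^2/2)$, with $\int\mu=1$, be the distribution far from the hole. Plane waves $e^{\lambda t+i\kappa x+i\eta\cdot y}$ on this background have the dispersion relation $|\eta|^2+\kappa^2+\chi(\lambda/|\kappa|)=0$, where

$$\chi(\zeta):=-\int\frac{v\mu'(v)}{v^2+\zeta^2}\,dv=-\int\frac{\mu'(v)}{v-i\zeta}\,dv,\qquad \Re\zeta>0. \tag{1.3}$$

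We make three assumptions.

- **(H1)** $\mu$ is a positive even Schwartz function, and $\mu'(v)\le-ce^{-v^2/c}$ for some $c>0$ and all large $v$.
- **(H2)** *(Penrose condition)* The continuous extension of $\chi$ to $\{\Re\zeta\ge0\}$ takes no value in $(-\infty,0]$.
- **(H3)** $\mu''(0)>0$, that is, $F_0'(0)>0$.

By (H2), $\chi(0)>0$. Rescaling $X$ and $v$, we assume that $\chi(0)=1$.

### 1.2. Small electron holes

Fix $p\in[2,9/2)$ and set $q=p+1/2$. We use the power deficit model of Hutchinson [H2]:

$$F(E)=F_0(E_+)-\gamma\sqrt\varepsilon\,(-E/\varepsilon-1)_+^p,\qquad \phi=\varepsilon u. \tag{1.4}$$

The *free* electrons, $E>0$, carry the background profile. The *trapped* electrons, $E<0$, have a flat distribution with a deficit below the energy $-\varepsilon$. The Poisson equation becomes

$$-\Delta u+\nu_\varepsilon(u)=N(u),\qquad N(s):=a(s-1)_+^q, \tag{1.5}$$

where

$$a=\gamma\int(1-v^2/2)_+^p\,dv,\qquad \nu_\varepsilon(s)=\frac1\varepsilon\Big(\int F_0\big((v^2/2-\varepsilon s)_+\big)dv-1\Big).$$

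We use this formula for $0\le s\le\varepsilon^{-1/2}$, and extend $\nu_\varepsilon$ to an odd $C^1$ function that is affine beyond $\varepsilon^{-1/2}$. We also set $\nu_0(s)=s$.

**Definition 1.1.** Fix $m>0$. A *ground state* is a nonnegative, radially nonincreasing maximizer in $H^1(\mathbb R^3)$ of

$$J(u)=\int(u-1)_+^{q+1}dX\quad\text{under the constraint}\quad\int\Big(|\nabla u|^2+2\int_0^u\nu_\varepsilon\Big)dX\le m.$$

**Proposition 1.2.** *For small $\varepsilon\ge0$, ground states exist, and each solves (1.5) for some $a\simeq1$. For $\varepsilon>0$, (1.4) is then a steady state of (1.1), with $F$ positive and Lipschitz and $0<\phi\lesssim\varepsilon e^{-|X|/2}$.*

### 1.3. Main result

System (1.2) defines a strongly continuous group on

$$\mathcal H=\Big\{(f,\psi):\ \langle E\rangle f\in L^2,\ \psi\in\dot H^1(\mathbb R^3),\ \Delta\psi=\int f\,dv\Big\},$$

whose generator we call $\mathcal A$ (Section 5.1). Let

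$$w:=v-\operatorname{sgn}(v)\sqrt{2E_+},\qquad\text{so that}\qquad Dw=\partial_x\phi. \tag{1.6}$$

We call $f_0\in C^1_c(\{E\ne0\})$ *well prepared* if $\iint f_0\,w\,dX\,dv=0$ and if the integral of $f_0$ along every trajectory of $D$ vanishes. For closed trajectories the integral is taken over one period.

**Theorem 1.3.** *Assume (H1)–(H3). There is $\varepsilon_0=\varepsilon_0(\mu,p,m)>0$ such that every hole of Proposition 1.2 with $0<\varepsilon\le\varepsilon_0$ has the following properties.*

**(S) Spectral stability.** *The spectrum of $\mathcal A$ is contained in $i\mathbb R$.*

**(D) Damping up to displacement.** *For well-prepared data, the potential decomposes as $\psi(t)=\beta(t)\,\partial_x\phi+\psi^{dyn}(t)$, with*

$$\int_0^\infty\Big(|\beta'(t)|^2+\|\langle y\rangle^{-2}\nabla\psi^{dyn}(t)\|^2_{L^2}\Big)dt<\infty.$$

**Remark 1.4.**

1. The condition on trajectories excludes perturbations that only modify the steady state. The integral $\iint f_0w$ is the momentum given to the hole, in the spirit of [HZ].
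2. The Maxwellian itself violates (H3) and is not covered. Assumption (H3) is used only in Lemma 6.2. Without it, our proof confines the spectrum to a strip $|\Re\lambda|\le o(\sqrt\varepsilon)$.
3. The result is linear, and it concerns the limit system (1.1) rather than a finite magnetic field.

### 1.4. Prior work

**1.4.1. One dimension.** BGK waves originate in [BGK]. Instability theorems were proved in [GS1, Lin] for periodic waves and in [GS2] for solitary ones. Guo and Lin [GL2] found the first spectrally stable periodic waves. Bian, Grenier, Huang and Pausader [BGHP] classified generic small periodic waves and proved damping up to modulation. Related results now exist for the Vlasov–HMF model [HMF] and for periodic Vlasov–Maxwell equilibria [VM]. With a background charge adapted to the wave, linear damping was obtained in [Des, HM, Wed]. All these stability results concern equilibria that are periodic in one space variable.

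**1.4.2. Several dimensions.** Three-dimensional holes for (1.1) are constructed in [CP, CTT, KMO, H2], and unmagnetized ones in [NB]. The stability of multidimensional modes is posed as an open question in [NSY], and is studied there and in [FMGN] by simulation of cylindrical modes. Planar holes are known from simulations and formal analysis to be prone to transverse instabilities [MRCE, ONG], even at infinite magnetization [H1]. Hutchinson [H2] observes that static relaxation schemes for three-dimensional holes diverge, and attributes the persistence of such holes to the particle dynamics. To our knowledge, Theorem 1.3 is the first stability theorem for a BGK mode that depends on more than one space variable.

## 2. Additional material and remarks

### 2.1. Admissible backgrounds

Suppose that $\mu$ has exactly two maxima, separated by a minimum at $0$. By Penrose's criterion [Pen], (H2) then reduces to $\chi(0)>0$. For example, the average of two unit Maxwellians centered at $\pm v_b$ satisfies (H1)–(H3) for $1<v_b<v_c\approx1.307$.

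To produce other examples, and for later use, we record the behavior of $\chi$ at infinity. Since $-\int v\mu'=1$, we can fix $V$ such that (H1) applies for $v\ge V$ and $-\int_{-V}^Vv\mu'\ge1/2$.

**Lemma 2.1.** *Under (H1), $|\chi(\zeta)|\le C_0\min\{1,|\zeta|^{-2}\}$, and $\zeta^2\chi(\zeta)\to1$ at infinity. Moreover, there is $\zeta_0$ such that*

$$\Re\big(\zeta\chi(\zeta)\big)\ge ce^{-C|\zeta|^2}\qquad\text{for }|\zeta|\ge\zeta_0,\ \Re\zeta\ge0.$$

*Proof.* Both $\chi$ and $\zeta^2\chi-1$ are Cauchy transforms of Schwartz functions, which gives the first two claims. Next,

$$\Re(\zeta\chi)=\int(-v\mu')\frac{\Re\zeta}{|\zeta+iv|^2}\,dv.$$

For large $|\zeta|$ the kernel is almost constant on $|v|\le V$, so this region contributes at least $\Re\zeta/(4|\zeta|^2)$. The integrand is nonnegative elsewhere. This suffices if $\Re\zeta\ge1$. If $\Re\zeta\le1$, the interval $|v+\Im\zeta|\le\Re\zeta$ contributes at least $ce^{-C|\zeta|^2}$. ∎

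Now let $\mu$ satisfy only (H1) and (H2), as the Maxwellian does. Take an even $\theta\in C_c^\infty$ with $\int\theta=0$ and $\theta''(0)>-\mu''(0)$, and set $\mu_\delta=\mu+\delta^2\theta(\cdot/\delta)$. This changes $\chi$ by $O(\delta)$ uniformly, and Lemma 2.1 holds with the same $\zeta_0$ for all small $\delta$. Hence $\mu_\delta$ satisfies (H1)–(H3). Since $\mu_\delta\to\mu$ in $H^2$ and in $C^{1,\alpha}$ for $\alpha<1$, stable holes exist over backgrounds arbitrarily close to $\mu$.

### 2.2. Main ideas of the proof

**2.2.1. The dielectric operator.** Following [Gol, Lin, GL2], we eliminate $f$ and study an operator $\mathbf M(\lambda)$ acting on the potential. From [BGHP] we use three techniques: measuring frequencies on the trapping scale $\sqrt\varepsilon$, bounding the trapped response through Hölder estimates on orbit harmonics, and treating the translation mode separately.

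**2.2.2. The continuous spectrum.** On $\mathbb R^3$, oblique plasma waves fill all frequencies up to the plasma frequency. Thus $\mathbf M(\lambda)$ has no uniform inverse on $\dot H^1$. We introduce a $\lambda$-dependent norm in which the homogeneous resolvent is bounded and the deflection of the free electrons is small. The second property is a smoothing estimate of Kato type [Kat].

**2.2.3. The core.** The analogy between holes and gravitating systems goes back to Dupree [Dup]. The elliptic operator of the core has a negative direction. Conservation of phase-space area on each line compensates for it, as in Antonov's theory [Ant, GL1].

**2.2.4. Absorption by slow electrons.** Free electrons with $F'<0$ tend to amplify oscillations of a hole [H1]. We show that thermal electrons have an effect $O(\varepsilon)$, because the core exchanges no charge between field lines. Electrons of speed $\sqrt\varepsilon$ have an effect of order $\sqrt\varepsilon$, with the favorable sign under (H3). Proposition A.2 shows that this Fermi golden rule coefficient never vanishes, so no genericity assumption is needed.

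## 3. Notation

Implicit constants depend only on $\mu,p,m$ unless stated otherwise. We always take $\varepsilon$ small and $\Re\lambda>0$, and write

$$r=|X|,\qquad e=\partial_x\psi,\qquad z=\lambda/\sqrt\varepsilon.$$

The Fourier variables dual to $x,y$ are $\kappa,\eta$. We denote by $B=\{r\le R\}$ a fixed ball that contains $\{u\ge1\}$ for all ground states.

**Rescaled variables.** Replacing $v$ by $\sqrt\varepsilon\,v$ turns $E$ into $\varepsilon H$ and $D$ into $\sqrt\varepsilon D_u$, where

$$H=v^2/2-u,\qquad D_u=v\partial_x+u_x\partial_v.$$

On $\{E<0\}$, the measure $F'(E)\,dv$ becomes $W(H)\,dv$, with

$$W(H)=p\gamma(-H-1)_+^{p-1},\qquad \int W\,dv=N'(u).$$

The *core* is the set $\{H<-1\}$. We write $\Pi$ for the time average over closed trajectories.

**Norms.** Let

$$\sigma_\lambda(\kappa)^2=\kappa^2+\frac{\kappa^2}{\kappa^2+|\lambda|^2},$$

viewed as a Fourier multiplier in $x$. On a single line, set $|\psi|_\lambda=\|\sigma_\lambda\psi\|_{L^2_x}$. On $\mathbb R^3$, we use the dual norms

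$$\|\psi\|_\lambda=\|\langle y\rangle^{-2}\sigma_\lambda\psi\|_{L^2},\qquad\|\rho\|_\lambda^*=\|\langle y\rangle^{2}\sigma_\lambda^{-1}\rho\|_{L^2}.$$

Since $\kappa^2\le\sigma_\lambda^2\le1+\kappa^2$,

$$\|\langle y\rangle^{-2}e\|_{L^2}\le\|\psi\|_\lambda\le\|\psi\|_{H^1},\qquad\|\partial_xj\|_\lambda^*\le\|\langle y\rangle^2j\|_{L^2}. \tag{3.1}$$

For fixed $\lambda$ we also have $\|\psi\|_\lambda\lesssim_\lambda\|\psi\|_{\dot H^1}$ and $\|\rho\|_{\dot H^{-1}}\lesssim_\lambda\|\rho\|_\lambda^*$.

## 4. The holes and their elliptic operator

### 4.1. Existence and shape

*Proof of Proposition 1.2.* Extend $F_0$ smoothly to negative energies and differentiate the formula for $\nu_\varepsilon$. This gives

$$\nu_\varepsilon'(s)=A_1(\varepsilon s)+\sqrt{\varepsilon s}\,A_2(\varepsilon s),\qquad 0\le s\le\varepsilon^{-1/2},$$

with $A_1,A_2$ smooth and $A_1(0)=\chi(0)=1$. Hence $|\nu_\varepsilon'-1|\lesssim\varepsilon^{1/4}$ on $\mathbb R$, and $\nu_\varepsilon\to\nu_0$ in $C^\infty_{loc}(0,\infty)$.

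A concentrated test function shows that $\sup J\gtrsim1$. By symmetrization, we may take a maximizing sequence of nonnegative, radially nonincreasing functions. Their sets $\{u\ge1\}$ lie in a fixed ball. Since $q+1<6$, Rellich's theorem gives a maximizer.

Every maximizer saturates the constraint and solves (1.5) with some multiplier $a$. Testing with $u$ shows that $a\simeq1$. A subcritical bootstrap bounds $u$ uniformly in $L^\infty$, so the extension of $\nu_\varepsilon$ is never used, and $F>0$. The maximum principle gives $u>0$. Outside $B$ we have $\Delta u\ge u/2$, so comparison and the radial equation give

$$u+|\nabla u|+|\nabla^2u|\lesssim e^{-r/2}. \tag{4.1}$$

This completes the proof. ∎

**Lemma 4.1.** *(i) Any sequence of ground states with $\varepsilon\to0$ has a subsequence along which $a$ converges and $u$ converges, in $C^4_{loc}\cap H^2$, to a ground state $u_0$ for $\varepsilon=0$.*

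*(ii) Define $\varrho$ by $\varrho(r^2)=-u'(r)/r$. On bounded intervals, $\varrho$ is bounded in $C^3$, $\varrho\gtrsim1$ and $\varrho'\lesssim-1$, uniformly over ground states.*

*Proof.* By Harnack's inequality, $u$ is locally bounded below. Since $N\in C^{2,1/2}_{loc}$, Schauder estimates bound $u$ in $C^{4,1/2}_{loc}$. The constraint functionals agree up to a factor $1+O(\varepsilon^{1/4})$, so any limit is a maximizer. With (4.1), this proves (i).

Since $J(u)\gtrsim1$, we have $u(0)-1\gtrsim1$. Thus $u$ is smooth near the origin with uniform bounds, and $\varrho$ is locally bounded in $C^3$. The function $h=-u'/r\ge0$ solves

$$(r^4h')'=r^4\,U\,h,\qquad U=\nu_\varepsilon'(u)-N'(u),$$

and is therefore positive. Where $N'(u)\in[1/2,3/2]$, we have $N''(u)\gtrsim1$ and $\nu_\varepsilon''(u)=O(\sqrt\varepsilon)$. So $U$ changes sign at most once as $r$ increases, from negative to positive.

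The function $r^4h'$ vanishes at $0$ and at $\infty$. It follows that $U(0)<0$ and that $h'<0$ for $r>0$. Finally, $h'/r\to U(0)h(0)/5<0$ at the origin. Thus $\varrho>0>\varrho'$ everywhere, including for $\varepsilon=0$. Uniformity follows by compactness. ∎

### 4.2. An Antonov inequality

Let $u$ be a ground state for $\varepsilon=0$, and set $L=1-\Delta-N'(u)$.

**Proposition 4.2.** *For $\psi\in H^1(\mathbb R^3)$,*

$$\|\psi\|^2_{H^1}-\iint W|\psi-\Pi\psi|^2=\langle L\psi,\psi\rangle+\iint W|\Pi\psi|^2\ \ge\ 0,$$

*with equality only if $\psi$ is a multiple of $u_x$.*

*Proof.* The identity follows from $\int W\,dv=N'(u)$. Put $h=(u-1)_+$. Direct integration gives

$$\int W\,dv=aqh^{q-1},\quad\int W(-H-1)\,dv=aph^q,\quad\int W(-H-1)^2dv=ap\,\frac{p+1}{q+1}h^{q+1}.$$

Let $\varpi=1+\frac{q-1}p(-H-1)$. Then $\int W\varpi\,dv=N'(u)u-N(u)=-Lu$. Moreover,

$$d:=-\langle Lu,u\rangle=a\int\Big(qh^{q-1}+(2q-1)h^q+(q-1)h^{q+1}\Big),$$

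$$d':=\iint W\varpi^2=a\int\Big(qh^{q-1}+(2q-2)h^q+\frac{(q-1)^2(p+1)}{p(q+1)}h^{q+1}\Big).$$

Since $q-1<p<q$, we have $0<d'<d$.

The second-order condition for the maximizer shows that $L\ge0$ on a hyperplane, so $L$ has at most one negative direction. As in [Wei], write $\psi=\psi_1+tu$ with $\langle L\psi_1,u\rangle=0$. Then $\langle L\psi_1,\psi_1\rangle\ge0$, since otherwise $L$ would be negative on a plane. Because $\Pi\varpi=\varpi$, the Cauchy–Schwarz inequality gives $\iint W|\Pi\psi|^2\ge|t|^2d^2/d'$. Therefore

$$\langle L\psi,\psi\rangle+\iint W|\Pi\psi|^2\ge\langle L\psi_1,\psi_1\rangle+|t|^2d\,(d/d'-1)\ge0.$$

In case of equality, $t=0$ and $\Pi\psi=0$ on the core. Also $L\psi$ is a multiple of $Lu$, and pairing with $u$ gives $L\psi=0$.

In the sector of spherical harmonics of degree one, $u'$ is a null function of constant sign. So it spans the kernel in that sector, and $L$ is positive in higher degrees. Thus $\psi=cu_x+\psi_e$, where $\psi_e=\psi_{rad}+c'\cdot\nabla_yu$ is even in $x$ and $\psi_{rad}$ is radial.

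Since $\Pi u_x=0$, on each line we have

$$\int_0^{x_1}\frac{\psi_e(x)\,dx}{\sqrt{u(x)-u(x_1)}}=0\qquad\text{whenever }x_1>0,\ u(x_1)>1.$$

Abel's inversion formula gives $\psi_e=0$ in $\{u>1\}$. Hence $c'=0$, and $\psi_{rad}=0$ by uniqueness for the radial equation. ∎

## 5. The dielectric operator

### 5.1. Definition and splitting

By the continuity equation, (1.2) gives $\partial_t\psi=-\Delta^{-1}\partial_x\int vf\,dv$. In the unknowns $(f,\psi)$, the system is thus a bounded perturbation of the skew-adjoint operator $(-D,0)$, and it preserves the Poisson constraint. This defines $\mathcal A$.

For a weight $\Phi(E)$, set

$$Q_\Phi(\psi,\psi')=\iint\Phi(E)\,\big[(\lambda^2-D^2)^{-1}D\psi\big]\,\overline{D\psi'}\,dX\,dv.$$

We identify forms with operators, and define

$$\mathbf M(\lambda)=-\Delta-Q_{F'}:\ \dot H^1\to\dot H^{-1}.$$

This operator is holomorphic in $\lambda$, and $\mathbf M(\lambda)^*=\mathbf M(\bar\lambda)$.

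The equation $(\lambda-\mathcal A)(f,\psi)=(f_0,\psi_0)$ means that $f=(\lambda+D)^{-1}(f_0-F'D\psi)$ and $\Delta\psi=\int f\,dv$. Write $(\lambda+D)^{-1}=(\lambda-D)(\lambda^2-D^2)^{-1}$ and discard the term that is odd in $v$. The equation becomes

$$\mathbf M(\lambda)\psi=-\rho_0(\lambda),\qquad\rho_0(\lambda):=\int(\lambda+D)^{-1}f_0\,dv. \tag{5.1}$$

Here $\rho_0\in\dot H^{-1}$, because $\lambda\rho_0=\Delta\psi_0-\partial_x\int v(\lambda+D)^{-1}f_0\,dv$. So $\lambda$ is in the resolvent set of $\mathcal A$ whenever $\mathbf M(\lambda)$ is invertible.

Let $Q^0_\Phi$ denote the same form with $\phi=0$. We split

$$\mathbf M=\mathbf M_h-\mathbf P-\mathbf K,\qquad \mathbf M_h=-\Delta-Q^0_{F_0'},\quad\mathbf P=Q_{F'1_{E>0}}-Q^0_{F_0'},\quad\mathbf K=Q_{F'1_{E<0}}.$$

The symbol of $\mathbf M_h$ is $|\eta|^2+\kappa^2+\chi(\lambda/|\kappa|)$.

### 5.2. The homogeneous operator

**Lemma 5.1.** *The operator $\mathbf M_h:\dot H^1\to\dot H^{-1}$ is invertible, and its inverse $\mathbf G$ satisfies*

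$$\|\mathbf G\rho\|_\lambda+\|\langle y\rangle^{-2}\nabla\mathbf G\rho\|_{L^2}\lesssim\|\rho\|_\lambda^*. \tag{5.2}$$

*Moreover, as $\lambda\to0$,*

$$\|(\mathbf G-(1-\Delta)^{-1})\partial_xj\|_\lambda\le o(1)\,\|\langle y\rangle^2j\|_{L^2}. \tag{5.3}$$

*Proof.* Put $\zeta=\lambda/|\kappa|$ and $Z=\kappa^2+\chi(\zeta)$. For fixed $\lambda$, the quotient $Z/\kappa^2$ is continuous for $|\kappa|\in[0,\infty]$, with end values $1+\lambda^{-2}$ and $1$. By (H2), it avoids $(-\infty,0]$. The symbol is therefore comparable in modulus to $|\eta|^2+\kappa^2$, and $\mathbf M_h$ is invertible.

For (5.2), fix $\kappa$, so that $\mathbf G=(Z-\Delta_y)^{-1}$. If $\kappa^2\ge2C_0$, then $\Re Z\ge\kappa^2/2$ and $\sigma_\lambda\simeq|\kappa|$, and the bound holds without weights. If $\kappa^2\le2C_0$, then $Z$ and $\sigma_\lambda$ are bounded. By (B.3), it suffices to show that

$$\sigma_\lambda^2\,\log(2+1/|Z|)\lesssim1.$$

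There are two cases.

- If $|\lambda|^2\ge2C_0$, then $\sigma_\lambda^2\lesssim\kappa^2$, and Lemma 2.1 gives $|Z|\ge\kappa^2/2$.
- If $|\lambda|^2\le2C_0$, then $\sigma_\lambda^2\lesssim\langle\zeta\rangle^{-2}$. Also $|Z|\gtrsim e^{-C|\zeta|^2}$. For $|\zeta|\le\zeta_0$ this follows from (H2), and for $|\zeta|\ge\zeta_0$ from Lemma 2.1 and $\Re(\zeta Z)\ge\Re(\zeta\chi)$.

This proves (5.2).

For (5.3), split at $|\kappa|=|\lambda|^{1/2}$. Below this frequency, $|\kappa|/\sigma_\lambda$ and $|\kappa|\sigma_\lambda$ are $O(|\lambda|^{1/2})$, so both terms are small, the first by (5.2). Above it, $\chi(\zeta)=1+o(1)$. The two symbols then differ by $o(1)(1+\kappa^2)^{-2}$, while $|\kappa|\sigma_\lambda\le1+\kappa^2$. ∎

### 5.3. The free electrons

Fix a line $y$. For $E>0$, let

$$v_0=\sqrt{2E},\qquad v_E(x)=\sqrt{2(E+\phi)},\qquad b=\frac1{v_0}-\frac1{v_E}.$$

Then $0<b\le\min\{v_0^{-1},\phi v_0^{-3}\}$. Define

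$$Se(x)=\int_{-\infty}^x\exp\Big(-\lambda\int_{x'}^x\frac{d\xi}{v_E(\xi)}\Big)e(x')\,dx'.$$

Let $S^t$ be the transpose of $S$, and let $S_0$ be the operator $S$ with $\phi=0$.

In terms of the time $\tau$ along trajectories, $dx\,dv=d\tau\,dE$ and $D\psi\,d\tau=e\,dx$. The kernel of $(\lambda^2-D^2)^{-1}$ is $e^{-\lambda|\tau-\tau'|}/(2\lambda)$. Adding the two signs of $v$, the contribution of the line to $Q_\Phi$, for $\Phi$ supported in $E\ge0$, is

$$\lambda^{-1}\int\Phi(E)\,\langle(S+S^t)e,e'\rangle\,dE,\qquad e'=\partial_x\psi'. \tag{5.4}$$

Since $S^{-1}=S_0^{-1}-\lambda b$, we have

$$S=S_0+\lambda SbS_0,\qquad\lambda^{-1}(S-S_0)=S_0bS_0+\lambda S_0bSbS_0. \tag{5.5}$$

The kernel of $S$ is bounded by $1$. Hence

$$|Se|\le|S_0e|+|\lambda|\int b|S_0e|\,dx. \tag{5.6}$$

The same relations hold for transposes and adjoints.

**Lemma 5.2.** *Let $T$ be $S_0$, $S_0^t$ or one of their adjoints. Fix $E_*\ge0$, and let $\delta=\sqrt\varepsilon$ if $E_*=0$ and $\delta=\varepsilon$ if $E_*>0$. On each line, with constants depending on $E_*$,*

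$$I_1+I_2:=\int_{E_*}^\infty\!\!\int b|Te|^2dx\,dE+|\lambda|\int_{E_*}^\infty\Big(\int b|Te|\,dx\Big)^2dE\ \lesssim\ \delta\,e^{-c|y|}|\psi|_\lambda^2.$$

*Consequently, if $\Phi$ is bounded and supported in $[E_*,\infty)$, then on each line*

$$|(Q_\Phi-Q^0_\Phi)(\psi,\psi')|\lesssim\delta\|\Phi\|_\infty e^{-c|y|}|\psi|_\lambda|\psi'|_\lambda. \tag{5.7}$$

*In particular, $\|\mathbf P\psi\|_\lambda^*\lesssim\sqrt\varepsilon\,\|\psi\|_\lambda$.*

*Proof.* Apply (B.2) in the variable $|\lambda|/v_0$. For every $x$ and every $h\in L^2(\mathbb R)$,

$$\int_0^\infty|Th(x)|^2\,\frac{dE}{v_0^3}\le\frac{2\pi}{|\lambda|}\|h\|^2_{L^2}. \tag{5.8}$$

Minkowski's inequality then gives

$$I_2\le2\pi\|e\|_{L^2}^2\Big(\int\sup_{E\ge E_*}bv_0^{3/2}\,dx\Big)^2.$$

The supremum is at most $\phi^{1/4}$, and it is $O(\phi)$ if $E_*>0$. With (4.1), this bounds $I_2$.

For $I_1$, split $\psi=\psi_{lo}+\psi_{hi}$ at the frequency $|\kappa|=|\lambda|$. The definition of $\sigma_\lambda$ gives

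$$\|\partial_x\psi_{lo}\|_{L^2}^2\lesssim|\lambda|\,|\psi|_\lambda^2,\qquad\|\psi_{hi}\|_{H^1}\lesssim|\psi|_\lambda.$$

Since $bv_0^3\le\phi$, (5.8) bounds the contribution of $\psi_{lo}$ by $C|\psi|_\lambda^2\int\phi\,dx$.

For $\psi_{hi}$, we distinguish two ranges of energy.

- Where $v_0\le|\lambda|$, we apply (5.8) to $\partial_x\psi_{hi}$ and use $bv_0^3/|\lambda|\le bv_0^2$.
- Where $v_0\ge|\lambda|$, we integrate by parts to get $|T\partial_x\psi_{hi}|\le|\psi_{hi}|+|\lambda||T\psi_{hi}|/v_0$. We then apply (5.8) to $\psi_{hi}$ and use $|\lambda|bv_0\le bv_0^2$.

Together with $\|\psi_{hi}\|_{L^\infty}\lesssim|\psi|_\lambda$, this bounds the contribution of $\psi_{hi}$ by

$$C|\psi|^2_\lambda\int\Big(\sup_{E\ge E_*}bv_0^2+\int_{E_*}^\infty b\,dE\Big)dx.$$

Here $bv_0^2\le\min\{v_0,\phi/v_0\}$ and $\int_{E_*}^\infty b\,dE=\sqrt{2E_*+2\phi}-\sqrt{2E_*}$. Both are $O(\sqrt\phi)$, and both are $O(\phi)$ if $E_*>0$. This proves the first estimate.

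Finally, (5.7) follows from (5.4), (5.5) and the Cauchy–Schwarz inequality. ∎

### 5.4. The core

We use rescaled variables. On a closed trajectory, let $\omega$ be the frequency. Let $\Theta(x,H)\in[0,\pi]$ be the angle measured from the left turning point, extended by $0$ and $\pi$ outside the trajectory (Appendix A.1). Put $g_n=\sin n\Theta\in L^2_x$.

The function $D_u\psi$ is odd in the angle, with sine coefficients $(2\omega/\pi)\int eg_n\,dx$. Therefore $\mathbf K\psi=-\partial_x(k(z)e)$, where $k(z)$ acts on each line by

$$k(z)=\frac4\pi\sum_{n\ge1}\int\frac{W(H)\,\omega}{z^2+n^2\omega^2}\;g_n\otimes g_n\,dH. \tag{5.9}$$

The function $k(z)e$ is supported in $B$ and depends only on $e|_B$. Formula (5.9) also makes sense for $\varepsilon=0$.

**Lemma 5.3.** *Uniformly over lines and ground states, the following hold.*

*(i) The operator $k(z)$ extends to $\Re z\ge0$, is $C^{1/8}$ in $z$ for the operator norm on $L^2_x$, and satisfies $\|k(z)\|\lesssim\langle z\rangle^{-1/2}$.*

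*(ii) The set of all $\partial_x(k(z)e)$ with $\|e\|_{L^2(B)}\le1$ is precompact in $\dot H^{-1}$.*

*(iii) If $u\to u_0$ as in Lemma 4.1 and $z\to z_\infty$, then on each line $k(z)$ converges in norm to the operator $k_0(z_\infty)$ associated with $u_0$.*

*Proof.* By Lemma A.1, we can use $\omega$ as the variable of integration. The $n$-th term of (5.9) becomes

$$n^{-2}\int\frac{B_n(\omega)}{(z/n)^2+\omega^2}\,d\omega,\qquad B_n=\frac4\pi W\omega\Big|\frac{dH}{d\omega}\Big|\,g_n\otimes g_n.$$

The frequencies lie in a fixed compact subset of $(0,\infty)$. The density $B_n$ vanishes at both ends of its interval: $W=0$ at the edge of the core, and $g_n=0$ at the bottom of the well. We extend it by zero. In the Hilbert–Schmidt norm, Lemma A.1 gives $\|B_n\|\lesssim1$ and

$$\|B_n(\omega)-B_n(\omega')\|\lesssim\min\{1,n|\omega-\omega'|^{1/4}\}\le n^{1/2}|\omega-\omega'|^{1/8}.$$

By (B.1), the $n$-th term has norm $O(n^{1/2}/(n^2+|z|^2))$ and Hölder seminorm $O(n^{-3/2})$. Summation proves (i).

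The function $g_n$ has total variation at most $2n$, so $\|1_{|\kappa|>\Lambda}\,g_n\|_{L^2}\lesssim n\Lambda^{-1/2}$. By interpolation, $1_{|\kappa|>\Lambda}B_n\to0$ in $C^{1/16}$ as $\Lambda\to\infty$. By (B.1) and the summable bound above, $\|1_{|\kappa|>\Lambda}k(z)\|\to0$ uniformly.

Now let $j=k(z)e$. The $\dot H^{-1}$ norm of $\partial_xj$ is the $L^2$ norm of $\kappa\hat j/|(\kappa,\eta)|$. This is uniformly small on $\{|\kappa|>\Lambda\}$ and on $\{|\kappa|\le\Lambda,\ |\eta|>\Lambda^2\}$. On the remaining bounded set, the functions $\hat j$ are bounded and equicontinuous, because $j$ is supported in $B$. This proves (ii).

For fixed $z$ with $\Re z>0$, (iii) follows from dominated convergence. The uniform continuity in (i) gives the general case. ∎

**Lemma 5.4.** *Let $\Re z\ge0$, and let $\psi\in H^1\setminus\{0\}$ solve*

$$(1-\Delta)\psi=-\partial_x\big(k_0(z)\,\partial_x\psi\big). \tag{5.10}$$

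*Then $\Re z=0$. If $z=0$, then $\psi$ is a multiple of $\partial_xu_0$.*

*Proof.* We have $\|\psi\|^2_{H^1}=\langle k_0(z)e,e\rangle$ and $\langle k_0(0)e,e\rangle=\iint W|\psi-\Pi\psi|^2$. The case $z=0$ is thus Proposition 4.2.

Let $\Re z>0$. If $z^2\notin\mathbb R$, taking imaginary parts in (5.9) shows that all the coefficients $\int eg_n\,dx$ vanish on the core. If $z>0$, the same follows from

$$\langle k_0(z)e,e\rangle\le\langle k_0(0)e,e\rangle\le\|\psi\|^2_{H^1},$$

since equality must hold throughout. In both cases $k_0(z)e=0$, so $\psi=0$, a contradiction. ∎

### 5.5. The translation mode

**Lemma 5.5.** *For $|z|\le1$,*

$$\|\mathbf Mu_x\|_\lambda^*\lesssim(|z|+\varepsilon^{1/4})|z|,\qquad\langle\mathbf Mu_x,u_x\rangle=z^2\Big(\int N(u)\,dX+O(|z|^{1/8}+\sqrt\varepsilon)\Big).$$

*Proof.* Differentiating (1.5) gives $-\Delta u_x-(\int F'dv)u_x=0$. Using (1.6), we obtain for test functions $\psi$

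$$\langle\mathbf M\psi,u_x\rangle=\lambda^2\iint F'\big[(\lambda^2-D^2)^{-1}\psi\big]u_x=-z^2\iint F'\big[(\lambda^2-D^2)^{-1}D\psi\big]w. \tag{5.11}$$

On the core, $w=Dx$. For free electrons, $w=v\cdot v_0b$. As in (5.4), it follows that

$$\langle\mathbf M\psi,u_x\rangle=-z^2\int k(z)e\,dX-\frac{z^2}\lambda\iint F_0'\,\langle(S+S^t)e,v_0b\rangle\,dE\,dy. \tag{5.12}$$

The first term is $O(|z|^2\|\psi\|_\lambda)$. For the second, note that

$$\int|F_0'|^2v_0^2b\,dE\lesssim\phi,\qquad\int(v_0b)^2dE\lesssim\phi.$$

By (5.6), the Cauchy–Schwarz and Minkowski inequalities, and Lemma 5.2, each line contributes at most

$$C\sqrt\varepsilon\,\big(I_1^{1/2}+|\lambda|^{1/2}I_2^{1/2}\big)\lesssim\varepsilon^{3/4}e^{-c|y|}|\psi|_\lambda$$

to the double integral. Since $|z|^2/|\lambda|=|z|/\sqrt\varepsilon$, the first estimate follows by duality, after replacing $\lambda$ by $\bar\lambda$.

Now take $\psi=u_x$. Both $u_x$ and $x$ have zero average on closed trajectories, so

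$$\int k(0)u_{xx}\,dX=\iint Wu_x\,x=\int x\,\partial_xN(u)\,dX=-\int N(u)\,dX.$$

With Lemma 5.3(i), this gives the main term. Since $u_x=Dw/\varepsilon$, the free electrons contribute to (5.11) the amount

$$\frac{z^2}\varepsilon\iint_{E>0}F_0'\,\big[w^2-\lambda^2w\,(\lambda^2-D^2)^{-1}w\big].$$

We have $\int_{E>0}w^2dv\lesssim\phi^{3/2}$, so the first part of the integral is $O(\varepsilon^{3/2})$. The second part is at most

$$C|\lambda|\iint\Big(\int v_0b\,dx\Big)^2dE\,dy\lesssim|\lambda|\varepsilon.$$

Since $|\lambda|\le\sqrt\varepsilon$, the lemma follows. ∎

## 6. Proof of Theorem 1.3

### 6.1. Approximate null vectors

In this subsection and the next, we consider a sequence of holes with $\varepsilon\to0$, together with sequences $\lambda$ and $\psi\in\dot H^1$. The index is omitted.

**Lemma 6.1.** *Suppose that $\|\psi\|_\lambda=1$ and $\|\mathbf M\psi\|_\lambda^*\to0$. Along a subsequence, $u\to u_0$, $z\to z_\infty\in i\mathbb R$ and $\|\psi-\psi_\infty\|_\lambda\to0$, where $\psi_\infty\in H^1\setminus\{0\}$ solves (5.10) at $z_\infty$.*

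*Proof.* Let $j=k(z)e$. Then

$$\mathbf M_h\psi=-\partial_xj+\mathfrak r,\qquad\mathfrak r:=\mathbf M\psi+\mathbf P\psi, \tag{6.1}$$

and $\|\mathfrak r\|_\lambda^*\to0$ by Lemma 5.2. By (5.2) and Lemma 5.3(i), $1\lesssim\langle z\rangle^{-1/2}+o(1)$. So $z$ is bounded, and $\lambda\to0$. By (5.3),

$$\|\psi+(1-\Delta)^{-1}\partial_xj\|_\lambda\to0.$$

By Lemma 5.3(ii), a subsequence of $-(1-\Delta)^{-1}\partial_xj$ converges in $H^1$ to some $\psi_\infty$, and (3.1) gives $\|\psi-\psi_\infty\|_\lambda\to0$. In particular $\psi_\infty\ne0$, and $e\to\partial_x\psi_\infty$ in $L^2(B)$. Lemma 5.3(iii) then gives (5.10), and Lemma 5.4 shows that $\Re z_\infty=0$. ∎

### 6.2. Absorption of neutral oscillations

**Lemma 6.2.** *If moreover $\|\mathbf M\psi\|_\lambda^*=o(\sqrt\varepsilon)$, then $z_\infty=0$.*

*Proof.* Suppose that $z_\infty=is$ with $s\neq0$. After complex conjugation, we may assume that $s>0$. Then $\Im\lambda^2>0$ and $|\lambda|\simeq\sqrt\varepsilon$. For a real weight $\Phi$, define

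$$\mathcal D_\Phi(\psi):=-\Im Q_\Phi(\psi,\psi)=\Im(\lambda^2)\iint\Phi(E)\,|(\lambda^2-D^2)^{-1}D\psi|^2.$$

We have $\mathcal D_{F'}(\psi)=\Im\langle\mathbf M\psi,\psi\rangle=o(\sqrt\varepsilon)$. By (H3), there is $E_1>0$ with $F_0'\ge c>0$ on $[0,E_1]$. Also $F'\ge0$ at negative energies. With $\Phi_1=F_0'1_{E>E_1}$, this gives

$$c\,\mathcal D_{1_{(0,E_1)}}(\psi)\le o(\sqrt\varepsilon)+|\mathcal D_{\Phi_1}(\psi)|. \tag{6.2}$$

**Step 1: fast electrons contribute $O(\varepsilon)$.** By (5.7) with $E_*=E_1$, and with $\zeta=\lambda/|\kappa|$,

$$\mathcal D_{\Phi_1}(\psi)=\iint d(\zeta)|\hat\psi|^2d\kappa\,d\eta+O(\varepsilon),\qquad d(\zeta)=\Im(\zeta^2)\int\frac{\Phi_1(v^2/2)\,v^2}{|v^2+\zeta^2|^2}\,dv.$$

The function $d$ is a Poisson integral of a bounded function, and $\Phi_1$ vanishes near $0$. Hence $|d(\zeta)|\lesssim\min\{1,|\zeta|^2\}$.

The same formula with $F_0'$ in place of $\Phi_1$ gives $\Im\chi(\zeta)$. For large $|\zeta|$, the denominator is almost constant on $|v|\le V$. The choice of $V$ then gives

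$$-\frac{\Im\chi(\zeta)}{\Im(\zeta^2)}\ge\frac1{4|\zeta|^4}+\int_{|v|>V}\frac{|v\mu'|}{|v^2+\zeta^2|^2}\,dv.$$

After enlarging $\zeta_0$, we conclude that $|d|\lesssim-\Im\chi$ for $|\zeta|\ge\zeta_0$.

We now use (6.1), where $\|j\|_{L^2}\lesssim1$ and $\|\mathfrak r\|_\lambda^*\lesssim\sqrt\varepsilon$. Let $P_{lo}$ be the projection on the frequencies $|\kappa|\le|\lambda|/\zeta_0$, that is, on $|\zeta|\ge\zeta_0$. It commutes with $\mathbf M_h$ and with the weights in $y$. On its range, $|\kappa|/\sigma_\lambda\lesssim|\lambda|$. By (5.2),

$$\iint_{|\zeta|\ge\zeta_0}|d||\hat\psi|^2\lesssim|\langle\mathbf M_hP_{lo}\psi,P_{lo}\psi\rangle|\lesssim\big(\|P_{lo}(\mathfrak r-\partial_xj)\|_\lambda^*\big)^2\lesssim\varepsilon+|\lambda|^2.$$

For $|\zeta|\le\zeta_0$, (H2) shows that the symbol of $\mathbf M_h$ has modulus $\gtrsim1+\kappa^2$. Therefore

$$\iint_{|\zeta|\le\zeta_0}|d||\hat\psi|^2\lesssim\iint\Big(|\zeta|^2\kappa^2|\hat j|^2+\frac{|\hat{\mathfrak r}|^2}{(1+\kappa^2)^2}\Big)\lesssim|\lambda|^2+\varepsilon.$$

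Thus the right-hand side of (6.2) is $o(\sqrt\varepsilon)$.

**Step 2: slow electrons do not see $\psi_\infty$.** Fix $\theta\in C_c^\infty(0,\infty)$ with $0\le\theta\le1$, and a bounded set $Y\subset\mathbb R^2$. Let $\mathcal S(\psi')^2$ be the contribution of the lines $y\in Y$ to $\varepsilon^{-1/2}\mathcal D_{\theta(\cdot/\varepsilon)}(\psi')$. Then $\mathcal S$ is a seminorm, and $\mathcal S(\psi)\to0$ by (6.2).

The symbol of $Q^0_{\theta(\cdot/\varepsilon)}$ is

$$\sqrt\varepsilon\int\frac{\theta(v^2/2)\,v^2}{v^2+z^2/\kappa^2}\,dv=O\big(\sqrt\varepsilon\,\kappa^2/|z|^2\big).$$

Together with (5.7), this shows that $\mathcal S(\psi')\le C\|\psi'\|_\lambda$, with $C$ depending on $\theta,Y,s$ but not on $\varepsilon$. Since $\|\psi-\psi_\infty\|_\lambda\to0$, we obtain $\mathcal S(\psi_\infty)\to0$.

For $H>0$, introduce

$$\mathcal T_u\psi_\infty(\omega,H,y)=\int_{\mathbb R}\partial_x\psi_\infty(x,y)\,e^{-i\omega\tau}dx,\qquad\tau=\int_0^x\frac{d\xi}{\sqrt{2(H+u(\xi,y))}}. \tag{6.3}$$

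Plancherel's theorem along each trajectory gives

$$\mathcal S(\psi_\infty)^2=\frac1\pi\int_Y\int\theta(H)\int\frac{\Im(z^2)}{|z^2+\omega^2|^2}\,|\mathcal T_u\psi_\infty|^2\,d\omega\,dH\,dy.$$

The kernel converges to $\frac\pi{2s}(\delta_s+\delta_{-s})$. By (5.10), $\psi_\infty$ decays exponentially with its derivatives outside $B$, so $\partial_x\psi_\infty\in L^1_x$ on almost every line. On such a line, $\mathcal T_u\psi_\infty\to\mathcal T_{u_0}\psi_\infty$ locally uniformly in $\omega$.

By Fatou's lemma and continuity in $H$, we find that $\mathcal T_{u_0}\psi_\infty(\pm s,H,y)=0$ for almost every $y$ and all $H>0$. Proposition A.2 then gives $\psi_\infty=0$, a contradiction. ∎

### 6.3. The resolvent estimate

For $\psi\in\dot H^1$, write

$$\psi=\alpha u_x+\psi^\perp,\qquad\alpha=\langle\partial_x\psi,u_{xx}\rangle/\|u_{xx}\|_{L^2}^2.$$

By (4.1), $|\alpha|\lesssim\|\psi\|_\lambda$.

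**Proposition 6.3.** *For small $\varepsilon$, all $\Re\lambda>0$ and all $\psi\in\dot H^1$, with $\rho=\mathbf M(\lambda)\psi$,*

$$\|\langle y\rangle^{-2}\nabla\psi^\perp\|_{L^2}+\min\{1,|z|\}\,|\alpha|\lesssim\varepsilon^{-1/2}\|\rho\|_\lambda^*+|z|^{-1}|\langle\rho,u_x\rangle|. \tag{6.4}$$

*Proof.* By (5.2) and Lemmas 5.2 and 5.3, every $\psi'\in\dot H^1$ satisfies

$$\|\langle y\rangle^{-2}\nabla\psi'\|_{L^2}\lesssim\|\mathbf M\psi'\|_\lambda^*+\|\psi'\|_\lambda. \tag{6.5}$$

**Case 1: $|z|\le z_0$.** For $z_0$ and $\varepsilon$ small, we have $\|\psi^\perp\|_\lambda\lesssim\|\mathbf M\psi^\perp\|_\lambda^*$. Otherwise, Lemmas 6.1 and 5.4 would produce a nonzero multiple of $\partial_xu_0$ with $\alpha=0$.

Put $\delta=|z|+\varepsilon^{1/4}$. Lemma 5.5 gives

$$\|\psi^\perp\|_\lambda\lesssim\|\mathbf M\psi^\perp\|^*_\lambda\lesssim\|\rho\|_\lambda^*+\delta|z||\alpha|.$$

Pair $\rho=\alpha\mathbf Mu_x+\mathbf M\psi^\perp$ with $u_x$. Since $\int N(u)\simeq1$, the same lemma gives

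$$|z|^2|\alpha|\lesssim|\langle\rho,u_x\rangle|+\delta|z|\,\|\psi^\perp\|_\lambda.$$

Decreasing $z_0$ and $\varepsilon$, we combine these bounds to get $|z||\alpha|\lesssim\|\rho\|_\lambda^*+|z|^{-1}|\langle\rho,u_x\rangle|$. We conclude by applying (6.5) to $\psi^\perp$. This fixes $z_0$.

**Case 2: $|z|\ge z_0$.** For small $\varepsilon$, we have $\|\psi\|_\lambda\lesssim\varepsilon^{-1/2}\|\rho\|_\lambda^*$. Otherwise there would be a sequence contradicting Lemma 6.2. We conclude by applying (6.5) to $\psi$. ∎

### 6.4. Proof of (S)

By Lemmas 5.1 and 5.2, $\mathbf{GP}$ has norm $O(\sqrt\varepsilon)$ for $\|\cdot\|_\lambda$. For fixed $\lambda$, we also have $\|\mathbf{GP}\psi\|_{\dot H^1}\lesssim_\lambda\|\psi\|_\lambda$. A Neumann series thus shows that $\mathbf M_h-\mathbf P:\dot H^1\to\dot H^{-1}$ is invertible.

The operator $\mathbf K$ is compact by Lemma 5.3(ii), so $\mathbf M(\lambda)$ is Fredholm of index zero. It is injective by (6.4), hence invertible. By (5.1), $\mathcal A$ has no spectrum in $\{\Re\lambda>0\}$. The reflection $v\mapsto-v$ conjugates $\mathcal A$ to $-\mathcal A$, which proves (S). ∎

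### 6.5. Proof of (D)

Constants may now depend on $\varepsilon$ and $f_0$. Since $f_0$ integrates to zero along trajectories, $f_0=Dh_0$, where $h_0$ is bounded and has compact support in $\{E\ne0\}$. Then

$$\rho_0(\lambda)=\partial_x\int v(\lambda+D)^{-1}h_0\,dv.$$

Using (1.6), the condition $\iint f_0w=0$ and two integrations by parts, we find

$$\lambda^{-1}\langle\rho_0(\lambda),\partial_x\phi\rangle=-\iint\big[(\lambda+D)^{-1}h_0\big]\,\partial_x\phi. \tag{6.6}$$

We claim that

$$\sup_{\Re\lambda>0}\int\Big(\big(\|\rho_0(\lambda)\|_\lambda^*\big)^2+|\lambda|^{-2}|\langle\rho_0(\lambda),u_x\rangle|^2\Big)\,d\Im\lambda<\infty. \tag{6.7}$$

We treat the trapped and free parts of $h_0$ separately.

*Trapped part.* Let $h_n(E,y)$ be the Fourier coefficients of $h_0$ in the angle. They are $O(1/|n|)$, because $Dh_0$ is bounded. In this paragraph, $\omega$ is the frequency of $D$. We have

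$$\int v\,e^{-tD}h_0\,dv=2i\sum_{n\ne0}\int h_n\,e^{-in\omega t}\sin n\Theta\,dE.$$

By Lemma A.1, $|dE/d\omega|$ is bounded on the support. Plancherel's theorem bounds the $L^2_t$ norm of the $n$-th term by $C|n|^{-3/2}$. So this current belongs to $L^2_{t,X}$, and it has compact support in $X$. The same argument shows that $t\mapsto\iint(e^{-tD}h_0)\,\partial_x\phi$ is in $L^2$, since $\Pi\partial_x\phi=0$. With (3.1) and (6.6), this gives (6.7).

*Free part.* Here $\iint(e^{-tD}h_0)\,\partial_x\phi$ decays exponentially, which controls (6.6).

Let $h$ be bounded with compact support in $\{E>0\}$. On the two branches, $(\lambda+D)^{-1}h$ equals $S(h/v_E)$ and $S^t(h/v_E)$. The function $b$ is bounded below on the support of $h$. By duality, (5.6) and Lemma 5.2,

$$\Big\|\partial_x\int v(\lambda+D)^{-1}h\,dv\Big\|_\lambda^*\lesssim\langle\lambda\rangle^{1/2}.$$

For $|\lambda|\le1$, we apply this to $h=h_0$. For $|\lambda|\ge1$, we apply it to $h=Df_0$ and use

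$$(\lambda+D)^{-1}h_0=\lambda^{-1}h_0-\lambda^{-2}f_0+\lambda^{-2}(\lambda+D)^{-1}Df_0.$$

This gives $\|\rho_0\|_\lambda^*\lesssim\langle\lambda\rangle^{-1}$, and (6.7) follows.

*Conclusion.* For large $\Re\lambda$, the Laplace transform of $\psi$ is $\tilde\psi=-\mathbf M(\lambda)^{-1}\rho_0(\lambda)$. This expression is holomorphic on $\{\Re\lambda>0\}$. By (6.4) and (6.7), both $\langle y\rangle^{-2}\nabla\tilde\psi^\perp$ and $\frac\lambda{1+\lambda}\tilde\alpha$ belong to the Hardy space $H^2$ of this half-plane.

Let $\alpha_1(t)=\int_0^te^{-(t-t')}\alpha(t')\,dt'$. By the Paley–Wiener theorem, $\langle y\rangle^{-2}\nabla\psi^\perp\in L^2_{t,X}$ and $\alpha_1'=\alpha-\alpha_1\in L^2_t$. We obtain (D) with

$$\beta=\alpha_1/\varepsilon,\qquad\psi^{dyn}=\psi^\perp+(\alpha-\alpha_1)u_x.\qquad∎$$

## Appendix A. Electron trajectories

### A.1. Trapped trajectories

On the line $y$, label the closed trajectories of $D_u$ by their turning points $\pm\sqrt A$.

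**Lemma A.1.** *On bounded sets of $(A,y)$, uniformly over ground states, $\omega$ and $H$ are $C^2$ in $A$, with $\omega\simeq1$, $\partial_A\omega\simeq-1$ and $\partial_AH\simeq1$. Moreover,*

$$\|\Theta(\cdot,A)-\Theta(\cdot,A')\|_{L^2_x}\lesssim|A-A'|^{1/4}.$$

*Proof.* We have $\partial_AH=\varrho(|y|^2+A)/2$. Set $x=-\sqrt A\cos\vartheta$. Then $v^2=(A-x^2)\Omega^2$, where

$$\Omega^2=\int_0^1\varrho\big(|y|^2+A\cos^2\vartheta+tA\sin^2\vartheta\big)\,dt.$$

It follows that

$$\frac\pi\omega=\int_0^\pi\frac{d\vartheta}\Omega,\qquad\Theta=\omega\int_0^{\vartheta}\frac{d\vartheta'}\Omega.$$

Lemma 4.1(ii) gives $\Omega\simeq1$ and $\partial_A\Omega\simeq-1$, which proves the claims about $\omega$.

Extend $\vartheta(x,A)$ by $0$ and $\pi$ outside the trajectory. The angle $\Theta$ is a Lipschitz function of $(\vartheta,A)$. The area between the graphs of $\vartheta(\cdot,A)$ and $\vartheta(\cdot,A')$ is $2|\sqrt A-\sqrt{A'}|$. This bounds the difference in $L^1$, and we interpolate with the $L^\infty$ bound. ∎

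### A.2. A uniqueness theorem along free trajectories

**Proposition A.2.** *Let $u$ be a ground state for $\varepsilon=0$, and let $s>0$. Suppose that $\psi\in H^1(\mathbb R^3)$ satisfies $(1-\Delta)\psi=0$ outside $B$. If the transform (6.3) satisfies $\mathcal T_u\psi(\pm s,H,y)=0$ for almost every $y$ and all $H>0$, then $\psi=0$.*

*Proof.* **Step 1: $\psi$ vanishes outside $B$.** For $r\ge R+1$, both $u$ and $e=\partial_x\psi$ are $O(e^{-r})$. Fix $\kappa\in(0,1)$ and take $H=s^2/(2\kappa^2)$. Then $|s\tau-\kappa x|\lesssim_{\kappa,s}\int u\,dx$. So, for large $|y|$, the hypothesis gives

$$\Big|\int e\,e^{-i\kappa x}dx\Big|\lesssim\int|e|\,dx\int u\,dx\lesssim|y|\,e^{-2|y|}.$$

On the other hand, this partial Fourier transform is a decaying solution of $(1+\kappa^2-\Delta_y)\hat e=0$ in $\{|y|>R\}$. Each of its angular Fourier coefficients is therefore a multiple of a Bessel function $K_n(\sqrt{1+\kappa^2}\,|y|)$. Since $\sqrt{1+\kappa^2}<2$, all these multiples vanish.

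Thus $\hat e(\kappa,y)=0$ for $0<\kappa<1$ and $|y|>R$. By analyticity in $\kappa$, we get $e=0$, and hence $\psi=0$, for $|y|>R$. As $\psi$ is real analytic outside $B$, it vanishes there.

**Step 2: $\psi$ vanishes in $B$.** Fix a line on which the hypothesis holds and $e\in L^2_x$. Let $e_*$ be the even or the odd part of $e$. Since $\tau$ is odd in $x$,

$$I(H):=\int_0^\infty e_*(x)\,\mathfrak c\big(s\tau(x,H)\big)\,dx=0\qquad(H>0),$$

with $\mathfrak c=\cos$ or $\mathfrak c=\sin$, respectively.

Suppose that $e_*\ne0$, and let $x_*\in(0,R]$ be the right end of its support. Then $I$ is holomorphic on $\mathbb C\setminus(-\infty,-u(x_*)]$, so it vanishes there.

Take $x_1\in(0,x_*)$, and let $H$ approach $-u(x_1)$ from either side of the cut. Since $u_x<0$ for $x>0$, dominated convergence applies. The two limits of $\tau$ agree for $x<x_1$. For $x>x_1$, they are $\tau_1\mp i\ell(x,x_1)$, where $\tau_1$ is the quarter period of the trajectory that turns at $x_1$, and

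$$\ell(x,x_1)=\int_{x_1}^x\frac{d\xi}{\sqrt{2(u(x_1)-u(\xi))}}.$$

Subtracting the two limits of $I$ gives

$$\mathfrak c'(s\tau_1)\int_{x_1}^{x_*}e_*(x)\sinh\big(s\,\ell(x,x_1)\big)\,dx=0.$$

By Lemma A.1, $\tau_1$ is strictly increasing in $x_1$, so the first factor has only isolated zeros. By continuity, the integral vanishes for every $x_1\in(0,x_*)$.

On the triangle $x_*/2\le x_1\le x\le x_*$, we can write $\sinh(s\ell)=\sqrt{x-x_1}\;h(x,x_1)$, with $h$ positive and $C^2$. Multiply the integral by $(x_1-x_2)^{-1/2}$ and integrate over $x_1\in(x_2,x_*)$. For $x_2\in(x_*/2,x_*)$, this gives

$$\int_{x_2}^{x_*}e_*(x)\,(x-x_2)\,\tilde h(x,x_2)\,dx=0,\qquad\tilde h(x,x_2)=\int_0^1\sqrt{\frac{1-t}t}\;h\big(x,x_2+t(x-x_2)\big)\,dt.$$

The kernel $\tilde h$ is positive and $C^2$. Differentiating twice in $x_2$, we obtain

$$|e_*(x_2)|\le C\int_{x_2}^{x_*}|e_*|\,dx\qquad\text{for almost every }x_2\in(x_*/2,x_*).$$

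Gronwall's lemma gives $e_*=0$ on this interval, which contradicts the definition of $x_*$. Hence $e=0$ on almost every line, and $\psi=0$. ∎

## Appendix B. Three classical bounds

**Cauchy transform.** Let $0<\alpha<1$. Let $\mathcal B\in C^\alpha(\mathbb R)$ take values in a Hilbert space and be supported in a fixed compact subset of $(0,\infty)$. By partial fractions and the Plemelj–Privalov theorem [Mus], the function $\mathcal C(\zeta)=\int\mathcal B(\omega)(\zeta^2+\omega^2)^{-1}d\omega$ extends to $\Re\zeta\ge0$, with

$$\sup_\zeta\langle\zeta\rangle^2\|\mathcal C(\zeta)\|+[\mathcal C]_{C^\alpha}\lesssim\|\mathcal B\|_{C^\alpha}. \tag{B.1}$$

**Laplace transform on a ray.** For $|\alpha|<\pi/2$,

$$\int_0^\infty\Big|\int_0^\infty\exp(-e^{i\alpha}\xi t)\,h(t)\,dt\Big|^2d\xi\le2\pi\|h\|_{L^2}^2. \tag{B.2}$$

Indeed, the Mellin transform turns this operator into a multiplier of squared modulus $\pi e^{2\alpha\varsigma}/\cosh(\pi\varsigma)\le2\pi$, for $\varsigma\in\mathbb R$.

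**Planar resolvent.** For $Z$ in a bounded subset of $\mathbb C\setminus(-\infty,0]$, in the operator norm of $L^2(\mathbb R^2)$,

$$\begin{aligned}\|\langle y\rangle^{-2}(Z-\Delta_y)^{-1}\langle y\rangle^{-2}\|&\lesssim\log(2+1/|Z|),\\ \|\langle y\rangle^{-2}\nabla_y(Z-\Delta_y)^{-1}\langle y\rangle^{-2}\|&\lesssim1.\end{aligned} \tag{B.3}$$

The kernel of the resolvent is $(2\pi)^{-1}K_0(\sqrt Z\,|y-y'|)$. For $\Re\xi\ge0$, we have $|K_0(\xi)|\lesssim\log(2+1/|\xi|)$ and $|\xi K_0'(\xi)|\lesssim1+|\xi|^{1/2}$. The first operator is thus Hilbert–Schmidt with the stated bound. The kernel of the second is at most $C\langle y\rangle^{-2}(1+|y-y'|^{-1})\langle y'\rangle^{-2}$, which defines a bounded operator.

## References

[Ant] V. A. Antonov, *Remarks on the problem of stability in stellar dynamics*, Soviet Astron. 4 (1961), 859–867.

[BGK] I. Bernstein, J. Greene, M. Kruskal, *Exact nonlinear plasma oscillations*, Phys. Rev. 108 (1957), 546–550.

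[BGHP] D. Bian, E. Grenier, W. Huang, B. Pausader, *Stability and instability of small BGK waves*, arXiv:2601.10030.

[CP] L.-J. Chen, G. K. Parks, *BGK electron solitary waves in 3D magnetized plasma*, Geophys. Res. Lett. 29 (2002), 1331.

[CTT] L.-J. Chen, D. J. Thouless, J.-M. Tang, *Bernstein–Greene–Kruskal solitary waves in three-dimensional magnetized plasma*, Phys. Rev. E 69 (2004), 055401.

[Des] B. Després, *Scattering structure and Landau damping for linearized Vlasov equations with inhomogeneous Boltzmannian states*, Ann. Henri Poincaré 20 (2019), 2767–2818.

[Dup] T. H. Dupree, *Theory of phase-space density holes*, Phys. Fluids 25 (1982), 277–289.

[FMGN] M. T. Franciscovich, J. McClung, K. Germaschewski, C. S. Ng, *Three-dimensional particle-in-cell simulations of two-dimensional Bernstein–Greene–Kruskal modes*, arXiv:2410.16585.

[FR] F. Filbet, L. M. Rodrigues, *Asymptotics of the three-dimensional Vlasov equation in the large magnetic field limit*, J. Éc. polytech. Math. 7 (2020), 1009–1067.

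[GL1] Y. Guo, Z. Lin, *Unstable and stable galaxy models*, Comm. Math. Phys. 279 (2008), 789–813.

[GL2] Y. Guo, Z. Lin, *The existence of stable BGK waves*, Comm. Math. Phys. 352 (2017), 1121–1152.

[Gol] M. V. Goldman, *Theory of stability of large periodic plasma waves*, Phys. Fluids 13 (1970), 1281–1289.

[GS1] Y. Guo, W. Strauss, *Instability of periodic BGK equilibria*, Comm. Pure Appl. Math. 48 (1995), 861–894.

[GS2] Y. Guo, W. Strauss, *Unstable BGK solitary waves and collisionless shocks*, Comm. Math. Phys. 195 (1998), 267–293.

[GSR] F. Golse, L. Saint-Raymond, *The Vlasov–Poisson system with strong magnetic field*, J. Math. Pures Appl. 78 (1999), 791–817.

[H1] I. H. Hutchinson, *Electron phase-space hole transverse instability at high magnetic field*, arXiv:1906.04065.

[H2] I. H. Hutchinson, *Synthetic multidimensional plasma electron hole equilibria*, arXiv:2101.09275.

[H3] I. H. Hutchinson, *Kinetic solitary electrostatic structures in collisionless plasma: phase-space holes*, Rev. Mod. Phys. 96 (2024), 045007.

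[HM] M. Hadžić, M. Moreno, *On absence of embedded eigenvalues and stability of BGK waves*, arXiv:2412.07025.

[HMF] D. Bian, E. Grenier, W. Huang, B. Pausader, *Stability and instability of small inhomogeneous steady states of the Vlasov–HMF model*, arXiv:2612.06658.

[HZ] I. H. Hutchinson, C. Zhou, *Plasma electron hole kinematics. I. Momentum conservation*, Phys. Plasmas 23 (2016), 082101.

[Kat] T. Kato, *Wave operators and similarity for some non-selfadjoint operators*, Math. Ann. 162 (1966), 258–279.

[KMO] V. L. Krasovsky, H. Matsumoto, Y. Omura, *On the three-dimensional configuration of electrostatic solitary waves*, Nonlin. Processes Geophys. 11 (2004), 313–318.

[Lin] Z. Lin, *Instability of periodic BGK waves*, Math. Res. Lett. 8 (2001), 521–534.

[MRCE] L. Muschietti, I. Roth, C. W. Carlson, R. E. Ergun, *Transverse instability of magnetized electron holes*, Phys. Rev. Lett. 85 (2000), 94–97.

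[Mus] N. I. Muskhelishvili, *Singular Integral Equations*, Noordhoff, 1953.

[NB] C. S. Ng, A. Bhattacharjee, *Bernstein–Greene–Kruskal modes in a three-dimensional plasma*, Phys. Rev. Lett. 95 (2005), 245004.

[NSY] C. S. Ng, S. J. Soundararajan, E. Yasin, *Electrostatic structures in space plasmas: stability of two-dimensional magnetic Bernstein–Greene–Kruskal modes*, arXiv:1106.4073.

[ONG] M. Oppenheim, D. L. Newman, M. V. Goldman, *Evolution of electron phase-space holes in a 2D magnetized plasma*, Phys. Rev. Lett. 83 (1999), 2344–2347.

[Pen] O. Penrose, *Electrostatic instabilities of a uniform non-Maxwellian plasma*, Phys. Fluids 3 (1960), 258–265.

[VM] *Spectral stability of 1.5D small periodic Vlasov–Maxwell electromagnetic equilibria*, arXiv:2612.46081.

[Wed] R. Weder, *Asymptotic stability of Bernstein–Greene–Kruskal (BGK) waves, Landau damping, and scattering theory*, arXiv:2606.16194.

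[Wei] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985), 472–491.
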